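\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{One-dimensional symmetry up to dimension eight\\
for phase transitions with an arbitrary potential\\
via barriers with long tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be any locally Lipschitz function. We prove that a bounded solution of
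\[
\Delta u=f(u)\quad\mbox{in }\R^n
\]
which is strictly increasing in one direction, with constant limits in that direction, is one-dimensional if $n\le 8$. We also prove that bounded minimizers of the associated energy are one-dimensional if $n\le 7$. Both dimensions are optimal.

These statements are due to Savin when $f$ is the derivative of a double-well potential with nondegenerate minima. Here the potential may vanish to any order at its minima and oscillate near them. The proof rests on a radial barrier with a long tail, which is moved in from infinity.

The argument extends to the $p$-Laplacian and covers the degenerate potentials $(1-u^2)^m$ for all $m>p>1$.
\end{abstract}

\section{Introduction}

In the gradient theory of phase transitions, a medium is described by a bounded function $u$ whose extreme values represent two pure phases. A potential $F$ measures the cost of each state, and a gradient term accounts for the cost of passing from one state to another. This leads, for $p\in(1,+\infty)$, to the energy
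\begin{equation}\label{energy}
\E(u,\Omega):=\int_\Omega \e(u)\,dx,\qquad \e(u):=\frac{|\nabla u|^p}{p}+F(u),
\end{equation}
and to the equation
\begin{equation}\label{eq}
\Delta_p u:=\dive\big(|\nabla u|^{p-2}\nabla u\big)=F'(u).
\end{equation}
The Allen--Cahn equation is the case $p=2$, $F(u)=(1-u^2)^2/4$.

Seen from far away, the interface of a minimizer resembles a minimal surface, and the potential only determines the surface tension. One therefore expects the rigidity of minimal surfaces in low dimension to be inherited by~\eqref{eq} whatever the potential is. In this paper we confirm this expectation, see Theorems~\ref{th:mon} and~\ref{th:min} below. Before stating them, we review what is known and explain where the shape of the potential has played a role.

\subsection{One-dimensional symmetry}

A function is one-dimensional if it depends only on $x\cdot\nu$ for some unit vector $\nu$. De Giorgi~\cite{DG} asked whether bounded entire solutions of the Allen--Cahn equation with $\partial_n u>0$ are one-dimensional for $n\le8$. This was proved for $n=2$ in~\cite{GG} and for $n=3$ in~\cite{AC}. In these dimensions the form of the nonlinearity is irrelevant: by the work of Alberti, Ambrosio and Cabr\'e~\cite{AAC}, the conclusion holds for every $F\in C^2$.

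In higher dimension, Savin~\cite{S1} proved the conjecture for $n\le8$ under the condition that $u\to\pm1$ pointwise as $x_n\to\pm\infty$, and he classified the minimizers for $n\le7$. Other proofs are given in~\cite{S2,Wa}, and the limit condition is relaxed in~\cite{FV2}. The examples in~\cite{DKW,LWW} show that the two dimensions are optimal. Savin's theorems concern potentials of double-well type, that is,
\begin{equation}\label{dw}
F(\pm1)=0\qquad\mbox{and}\qquad F>0\ \mbox{ in }(-1,1),
\end{equation}
and they require $F''(\pm1)>0$. Their counterpart for the $p$-Laplacian in~\cite{VSS} requires $F$ to behave like $(1-u^2)^p$ near the wells.

For the Allen--Cahn nonlinearity, the limit condition has recently been removed in dimension four~\cite{CFFFS,LLW}, and a proof up to dimension eight has been announced in~\cite{OA}. Those works classify stable solutions of that particular equation. We do not use them. Our results go in a different direction: we keep a condition on the limits and remove the conditions on the nonlinearity.

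\subsection{Potentials with degenerate wells}

For $F(u)=(1-u^2)^m$ with $m>p$, the one-dimensional transition approaches $\pm1$ at a polynomial rate. Even the density estimates of Caffarelli and C\'ordoba~\cite{CC} are then delicate. They were obtained for a range of $m$ in~\cite{DFV}, for nonlocal energies by Dipierro, Farina, Giacomin and Valdinoci~\cite{DFGV}, and for~\eqref{energy} with any $m>p$ by Savin and Zhang~\cite{SZ}.

Concerning symmetry, it is remarked in~\cite{S2}, without details, that the method extends to potentials of power type. The later paper~\cite{SZ} asks whether the theory of flat level sets extends to $m>p$, and settles the step about density estimates. We know of no proof of the symmetry results in this range, and of no version of them for a general nonlinearity.

A general potential causes two difficulties, both visible in the smooth example
\begin{equation}\label{example}
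F(u)=\exp\Big(-\frac1{1-u^2}\Big)\Big(2+\sin\frac1{(1-u^2)^2}\Big).
\end{equation}
First, the barriers of radius $R$ in~\cite{S2} vary only in a layer of width $O(\log R)$, and this is used to localize the comparison arguments. Such barriers are not available when the wells are very flat. Second, in~\cite{S2} a large barrier is placed above the solution by continuously enlarging a small one. The potential~\eqref{example} has local minima accumulating at the wells. These are constant solutions, and they obstruct such a deformation.

Our barrier resembles the one with which~\cite{DFGV} treats degenerate wells. There, the solution is compared with a radial barrier whose tail is as long as the potential demands. We build a barrier of this kind for every double-well potential and use it to prove rigidity instead of density estimates. We make no attempt to localize it or to enlarge it. It keeps its radius and is translated from infinity until it touches the solution.

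\subsection{Mathematical setting and main results}

Throughout the paper $n\ge2$, $p\in(1,+\infty)$ and $q:=\frac p{p-1}$. We write $x=(x',x_n)$, denote by $B'_r$ the balls of $\R^{n-1}$, and set $\omega_{n-1}:=|B_1'|$. The only standing assumption on the potential is that
\begin{equation}\label{F}
F\in C^1([-1,1])\quad\mbox{and}\quad F'\mbox{ is locally Lipschitz in }(-1,1).
\end{equation}
By a \emph{solution} we mean a weak solution $u\in W^{1,p}_{\rm loc}(\R^n)$ of~\eqref{eq} with $|u|\le1$. Solutions are of class $C^1$. Up to dividing $u$ by a constant, this setting includes all bounded entire solutions of $\Delta_pu=f(u)$ with $f$ locally Lipschitz.

\begin{defn}[Minimizer]
A solution $u$ is a minimizer if $\E(u,B)\le\E(v,B)$ for every ball $B$ and every $v\in u+W^{1,p}_0(B)$ such that $\inf_{\R^n} u\le v\le\sup_{\R^n} u$.
\end{defn}

The constraint on the competitors makes this notion weaker than the usual one. Our main results are the following.

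\begin{thm}[Monotone solutions]\label{th:mon}
Let $n\le8$, let $F$ satisfy~\eqref{F}, and let $u$ be a solution with $\partial_nu>0$ in $\R^n$. Assume that the pointwise limits
\[
\underline u(x'):=\lim_{x_n\to-\infty}u(x',x_n)\qquad\mbox{and}\qquad
\overline u(x'):=\lim_{x_n\to+\infty}u(x',x_n)
\]
are constant or, more generally, that each of them is a monotone function of one Euclidean variable.

Then $u$ is one-dimensional.
\end{thm}

\begin{thm}[Minimizers]\label{th:min}
Let $n\le7$, let $F$ satisfy~\eqref{F}, and let $u$ be a minimizer. If $p>2$, assume also that
\begin{equation}\label{nointer}
\mbox{the minimum of $F$ on $[\inf u,\sup u]$ is not attained in $(\inf u,\sup u)$.}
\end{equation}

Then $u$ is one-dimensional.
\end{thm}

For the Laplacian, neither theorem asks anything of $F$ besides~\eqref{F}. Condition~\eqref{nointer} holds for $(1-u^2)^m$. It also holds whenever $F$ satisfies~\eqref{dw} and $u$ minimizes among all competitors with values in $[-1,1]$, since in that case $\E(u,B_r)=O(r^{n-1})$ and so $\inf F(u)=0$.

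\begin{rem}
Let $p=2$ and $F\in C^2$. Then $\underline u$ and $\overline u$ are stable solutions in $\R^{n-1}$, and bounded stable solutions of one variable are monotone, see~\cite{AAC}. Hence, for every such $F$ and $n\le 8$, Theorem~\ref{th:mon} reduces De Giorgi's question in $\R^n$, without the limit condition, to the one-dimensional symmetry of stable solutions in $\R^{n-1}$. We do not address the latter problem.
\end{rem}

Both theorems come from a statement valid in every dimension. When $F$ satisfies~\eqref{dw}, we set
\begin{equation}\label{sigma}
\mu(s):=\big(qF(s)\big)^{1/q}\qquad\mbox{and}\qquad\sigma:=\int_{-1}^1\mu(s)\,ds,
\end{equation}
so that $\e(v)\ge\mu(v)|\nabla v|$ by Young's inequality. The map $s\mapsto\int_0^s(qF)^{-1/p}$ sends $(-1,1)$ onto an open interval $I$. We call $g$ its inverse, extended continuously by $\pm1$ if $I\ne\R$. For each unit vector $\nu$, the function $g(x\cdot\nu)$ solves~\eqref{eq} in $\{x\cdot\nu\in I\}$ and has no critical points there.

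\begin{defn}[Asymptotic flatness]\label{def:flat}
A solution $u$ is asymptotically flat if, for every $\delta\in(0,1)$ and every sufficiently large $L$, there is a unit vector $\nu$, possibly depending on $\delta$ and $L$, such that
\[
\pm u\ge1-\delta\quad\mbox{in }B_L\cap\{\pm x\cdot\nu\ge\delta L\}.
\]
\end{defn}

\begin{thm}[Rigidity of flat solutions]\label{th:flat}
Let $F$ satisfy~\eqref{dw} and~\eqref{F}, and let $u$ be an asymptotically flat solution. Assume that, for some $\Theta<2$,
\begin{equation}\label{mult}
\E(u,B_r(x))\le\Theta\,\sigma\,\omega_{n-1}r^{n-1}\quad\mbox{for all $x\in\R^n$ and $r>0$.}
\end{equation}

Then $u(x)=g(x\cdot\nu+c)$ for some unit vector $\nu$ and some $c\in\R$.
\end{thm}

To prove it, we raise the barriers vertically until they touch $u$, and we study the surface formed by their centers. A single inequality for the curvatures of this surface, namely~\eqref{key}, shows that it is almost superharmonic and that the contact points lie over almost all of the base. Doing the same from the other side and using~\eqref{mult}, we find that the rescaled zero set converges to a harmonic graph. No Harnack inequality for level sets is needed.

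Several ingredients come from earlier work. The construction of barriers by perturbing the first integral, the analysis near a contact point, and the use of the energy to exclude two sheets are due to Savin~\cite{S1,S2}. A perturbed profile of finite length for degenerate power wells appears in~\cite[Section~3]{SZ}. The measure estimate is a form of the Alexandrov--Bakelman--Pucci method with distance functions, as in~\cite{Ca,S1}. We also rely on Modica's gradient bound and monotonicity formula~\cite{M1,M3,CGS}.

\medskip

Section~\ref{sec:aux} lists the known results that we need. The barrier is built in Section~\ref{sec:bar}. Theorem~\ref{th:flat} is proved in Section~\ref{sec:flat}, and Theorems~\ref{th:mon} and~\ref{th:min} in Section~\ref{sec:main}. Appendix~\ref{app} verifies two classical facts under the weak assumption~\eqref{F}.

\section{Some auxiliary results}\label{sec:aux}

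\subsection{Regularity and comparison}

By~\cite{DB,To}, all solutions are bounded in $C^{1,\alpha}(\R^n)$ by the same constant, for some $\alpha\in(0,1)$. Thus any sequence of solutions has a subsequence converging in $C^1_{\rm loc}$ to a solution. Where $\nabla u\ne0$ we have $|u|<1$, and $u$ is of class $C^2$ by Schauder theory. We will use two forms of the maximum principle.
\begin{itemize}
\item[(T)] If $v\le w$ solve~\eqref{eq} in a connected open set, one of them has no critical points, and they agree at one point, then $v\equiv w$. Indeed, near a contact point $w-v$ solves a linear uniformly elliptic equation with bounded coefficients.
\item[(H)] If $B$ is a ball, $v\in C^1(\overline B)$, $\Delta_pv$ is positive and bounded in $B$, and $v$ attains its maximum at $x_0\in\partial B$, then $\nabla v(x_0)\neq0$. See~\cite[Theorem~5]{Va}.
\end{itemize}

The next two lemmas go back to~\cite{M1,CGS} and to~\cite{AAC}, respectively. They are proved in Appendix~\ref{app}.

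\begin{lem}\label{lem:mod}
If $F\ge0$ in $[-1,1]$, then every solution satisfies $|\nabla u|^p\le qF(u)$ in $\R^n$.
\end{lem}

\begin{lem}\label{lem:AAC}
Let $u$ be a solution with $\partial_nu>0$. Then $\E(u,B)\le\E(v,B)$ for every ball $B$ and every $v\in u+W^{1,p}_0(B)$ with $\underline u\le v\le\overline u$.
\end{lem}

\subsection{$\Gamma$-convergence and minimal cones}

For $L>0$ we consider the rescaled energy
\[
\E_L(v,\Omega):=\int_\Omega\Big(\frac{L^{1-p}}p|\nabla v|^p+LF(v)\Big)\,dx,
\]
which satisfies $\E_L(u(L\,\cdot),\Omega)=L^{1-n}\E(u,L\Omega)$.

\begin{thm}[\cite{M2,B}]\label{th:gamma}
Let $F$ be continuous and satisfy~\eqref{dw}, and let $L_k\to+\infty$.

If $|v_k|\le1$ and $\sup_k\E_{L_k}(v_k,B_r)<+\infty$ for each $r$, then a subsequence of $v_k$ converges in $L^1_{\rm loc}$ to $\chi_E-\chi_{E^c}$ for some set $E$. Along it, $\sigma\Per(E,\Omega)\le\liminf_k\E_{L_k}(v_k,\Omega)$ for every bounded open set $\Omega$.

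Conversely, if $E$ has finite perimeter in a ball $B$, there are $v_k\to\chi_E-\chi_{E^c}$ in $L^1(B)$ with $|v_k|\le1$ and $\E_{L_k}(v_k,B)\to\sigma\Per(E,B)$.
\end{thm}

\begin{thm}[\cite{Si}, see~\cite{Gi}]\label{th:cones}
Let $E\subset\R^n$ minimize the perimeter in every ball, and let $r^{1-n}\Per(E,B_r)$ be a positive constant. Then $E$ is a cone. It is a half-space if $n\le7$. If $n=8$, then $\partial E\setminus\{0\}$ is smooth, and $E$ is a half-space provided that it is invariant under the translations in one direction.
\end{thm}

\section{Construction of a barrier with a long tail}\label{sec:bar}

In this section and in the next one, $F$ satisfies~\eqref{dw} and~\eqref{F}. We say that $w$ \emph{touches} $u$ at $x_0$ if $u\le w$ in $\R^n$ and $u(x_0)=w(x_0)$.

\begin{thm}\label{th:bar}
For every $\eps\in(0,1)$ there exist $s_*\in(-1,0)$ and $T>0$ with the following property. For all large $R$ there is a nondecreasing function $g_R\in C^1(\R)$ such that:
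\begin{itemize}
\item[(i)] $g_R(0)=0$, $\inf g_R>-1$ and $g_R(R/2)>1$. Moreover, $\min\{g_R,1\}\to g$ uniformly as $R\to+\infty$.
\item[(ii)] The interval $\{s_*\le g_R\le0\}$ is contained in $[-T,0]$. On this interval $g_R$ is of class $C^2$, $g_R'>0$ and
\begin{equation}\label{ode}
\big((g_R')^{p-1}\big)'\le F'(g_R)+\frac\eps R\,(g_R')^{p-1}.
\end{equation}
\item[(iii)] If $y\in\R^n$ and the function
\[
w_{R,y}(x):=g_R\big(|x-y|-R\big)
\]
touches a solution $u$ at $x_0$, then $s_*<u(x_0)<0$.
\end{itemize}
\end{thm}

\begin{proof}
Taking $s_*$ close to $-1$, we can find $\varphi\in C([-1,1])$ such that
\[
\varphi=-2n\ \mbox{ in }[-1,s_*],\qquad \varphi\ge0\ \mbox{ in }[0,1],\qquad\varphi\le\frac\eps2\ \mbox{ in }[-1,1],\qquad
2\delta_0:=\int_{-1}^0\mu\varphi>0.
\]
For $\delta\in(0,\delta_0)$ we define
\[
h(s):=F(s)+\frac1R\Big(\int_{-1}^s\mu\varphi-\delta\Big).
\]
Then $h\in C^1([-1,1])$ and $h(-1)<0$. For $R$ large, independently of $\delta$,
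\begin{equation}\label{h}
h<F\ \mbox{ in }[-1,s_*],\qquad h\ge\frac F2\ \mbox{ in }[s_*,0],\qquad h\ge F+\frac{\delta_0}R\ \mbox{ in }[0,1].
\end{equation}
In particular, the largest zero $s_R$ of $h$ lies in $(-1,s_*)$.

We select $\delta$ by averaging. For each $s\in(-1,0)$, the value $h(s)$ is an affine function of $\delta$ with slope $-1/R$. Hence
\[
\frac1{\delta_0}\int_0^{\delta_0}h(s)^{-1/p}\chi_{\{h(s)>0\}}\,d\delta\le\frac R{\delta_0}\int_0^{\delta_0/R}t^{-1/p}\,dt=q\Big(\frac R{\delta_0}\Big)^{1/p}.
\]
Integrating in $s$, we find $\delta\in(0,\delta_0)$ for which $\int_{s_R}^0h^{-1/p}\le q(R/\delta_0)^{1/p}$. We fix such a $\delta$. Using also the last inequality in~\eqref{h}, we see that for $R$ large
\[
H(s):=\int_0^s(qh)^{-1/p}\qquad\mbox{satisfies}\qquad|H|\le CR^{1/p}<\frac R2\quad\mbox{in }[s_R,1].
\]

Let $g_R:=H^{-1}$ in $[H(s_R),H(1)]$. In the interior of this interval $g_R$ is of class $C^2$, and
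\begin{equation}\label{first}
(g_R')^p=qh(g_R),\qquad\big((g_R')^{p-1}\big)'=h'(g_R)=F'(g_R)+\frac{(\mu\varphi)(g_R)}R.
\end{equation}
We extend $g_R$ to the left by the constant $s_R$, and to the right as an affine function with slope $(qh(1))^{1/p}>0$. Since $h(s_R)=0$, we have $g_R\in C^1(\R)$.

As $R\to+\infty$ we have $h\to F$ uniformly. So $s_R\to-1$ and $H\to g^{-1}$ locally uniformly in $(-1,1)$. By monotonicity, (i) follows.

In $[s_*,0]$ we have $(qh)^{1/q}\ge\mu/2$, and thus $\mu\varphi\le\eps(qh)^{1/q}$. This and~\eqref{first} give (ii), with $T:=\int_{s_*}^0(qF/2)^{-1/p}$.

To prove (iii), let $w:=w_{R,y}$ and $s:=u(x_0)\in[s_R,1]$. Note that $\nabla u(x_0)=\nabla w(x_0)$. We exclude three cases.

If $s\ge0$, then $|\nabla u(x_0)|^p=qh(s)>qF(s)$, against Lemma~\ref{lem:mod}.

If $s_R<s\le s_*$, then both functions are $C^2$ near $x_0$, their common gradient at $x_0$ is not zero, and $|x_0-y|\ge R/2$. By~\eqref{h} and~\eqref{first} we reach the contradiction
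\[
F'(s)=\Delta_pu(x_0)\le\Delta_pw(x_0)=h'(s)+\frac{n-1}{|x_0-y|}\big(qh(s)\big)^{1/q}\le F'(s)-\frac{2\mu(s)}R.
\]

If $s=s_R$, we observe that $h'(s_R)\ge0$, and so $F'(s_R)\ge2n\mu(s_R)/R>0$. The set $\{w=s_R\}$ is a closed ball containing $x_0$. It contains a small ball $B$ with $x_0\in\partial B$ in which $F'(u)>0$. Since $u\le s_R$ in $B$ and $\nabla u(x_0)=0$, this contradicts (H).
\end{proof}

In the next two lemmas $\eps$ is fixed. The first is a qualitative form of~\cite[Lemma~2.2]{S2}.

\begin{lem}\label{lem:contact}
Let $R_k\to+\infty$, and assume that $w_{R_k,y_k}$ touches a solution $u_k$ at $x_k$. Set
\[
\nu_k:=\frac{x_k-y_k}{|x_k-y_k|}\qquad\mbox{and}\qquad z_k:=y_k+R_k\nu_k.
\]
Then $\dist(z_k,\{u_k=0\})\to0$. If $\nu_k\to\nu$, then $u_k(z_k+x)\to g(x\cdot\nu)$ in $C^1_{\rm loc}(\{x\cdot\nu\in I\})$.
\end{lem}

\begin{proof}
It suffices to argue along subsequences. By Theorem~\ref{th:bar}, $x_k=z_k+t_k\nu_k$ with $t_k\in[-T,0]$. We may assume that $\nu_k\to\nu$, $t_k\to t$ and $u_k(z_k+\cdot)\to v$ in $C^1_{\rm loc}$.

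Since $|z_k+x-y_k|-R_k\to x\cdot\nu$, we have $v(x)\le g(x\cdot\nu)$, with equality at $t\nu$. Also $g(t)\in[s_*,0]$, so $t\in I$. By (T), $v(x)=g(x\cdot\nu)$ whenever $x\cdot\nu\in I$. In particular $v$ changes sign in every neighborhood of the origin, which gives the first claim.
\end{proof}

The second lemma provides the initial position of the barriers.

\begin{lem}\label{lem:inf}
Let $u$ be an asymptotically flat solution, and let $R$ be large enough. If $|y|\ge8R$ and $u<0$ in $B_{|y|/2}(y)$, then $u<w_{R,y}$ in $\R^n$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:contact}, if $R$ is large then $w_{R,\tilde y}$ cannot touch $u$ when $u<0$ in $B_{2R}(\tilde y)$. Moreover, $w_{R,\tilde y}>1$ outside $B_{3R/2}(\tilde y)$. So the inequality $u<w_{R,\tilde y}$ propagates along any path of centers whose $2R$-neighborhood lies in $\{u<0\}$.

Let $\rho:=|y|$. As $R$ is large, Definition~\ref{def:flat} applies with $L=4\rho$, some $\delta\le1/40$ and some $\nu$. Since $u<0$ in $B_{\rho/2}(y)$, we have $y\cdot\nu\le-\rho/2+\rho/10$. Put $y_1:=-2\rho\nu$. As $2R\le\rho/4$, the $2R$-neighborhood of the segment from $y$ to $y_1$ lies in $B_{4\rho}\cap\{x\cdot\nu\le-\rho/10\}$. So does $B_{|y_1|/2}(y_1)$. In this set $u\le-1+\delta$.

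We can therefore repeat the construction from $y_1$. We obtain a polygonal path with vertices $y,y_1,y_2,\dots$, where $|y_j|=2^j\rho$, whose $2R$-neighborhood lies in $\{u<0\}$. Along the way $\delta$ can be sent to zero, so that $\sup_{B_{2R}(y_j)}u\to-1$. Since $\inf g_R>-1$, we get $u<w_{R,y_j}$ for large $j$. This inequality propagates back to $y$.
\end{proof}

\section{Proof of Theorem~\ref{th:flat}}\label{sec:flat}

The assumptions are invariant under rigid motions, so we may suppose that $u(0)=0$. For $L>0$, let $\theta(L)$ be the least $\theta\in[0,L]$ for which there is a unit vector $\nu$ with
\[
\pm u>0\quad\mbox{in }B_L\cap\{\pm x\cdot\nu>\theta\}.
\]
The function $\theta(\cdot)$ is nondecreasing, and $\theta(L)/L\to0$ as $L\to+\infty$. The main step is the following.

\begin{prop}\label{prop:theta}
We have $\theta(L)=0$ for every $L>0$.
\end{prop}

Until the end of its proof we assume, for a contradiction, that $\theta_0:=\theta(L_0)>0$ for some $L_0$.

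\subsection{Choice of the scales}

For each integer $k\ge L_0$, pick $L_k\ge k$ at which $\theta(L)/L$ is at least half of its supremum over $[k,+\infty)$. With $\theta_k:=\theta(L_k)$ and $\beta_k:=\theta_k/L_k$, we have
\begin{equation}\label{scales}
\theta_k\ge\theta_0,\qquad\beta_k\to0,\qquad\theta(\ell)\le2\beta_k\ell\quad\mbox{for all }\ell\ge L_k.
\end{equation}
Let $u_k$ be a rotation of $u$ for which $e_n$ is an optimal direction in $B_{L_k}$. From now on we write $L$, $\theta$, $\beta$ for $L_k$, $\theta_k$, $\beta_k$.

We claim that there is $C_0$ such that, for large $k$,
\begin{equation}\label{growth}
\mbox{if $|x|\le\beta^{-3/2}L$ and $x_nu_k(x)\le0$, then}\quad|x_n|\le C_0\,\theta\Big(1+\frac{|x'|}L\Big)^{3/2}.
\end{equation}
Let $\nu_j$ be an optimal direction for $u_k$ in $B_{2^jL}$, with $\nu_0=e_n$. Then $|\nu_j-\nu_{j+1}|\le16\beta$. Otherwise, by~\eqref{scales}, $u_k$ would be both positive and negative at the point $2^{j-1}L(\nu_j-\nu_{j+1})/|\nu_j-\nu_{j+1}|$. It follows that $|x_n|\le(2+16j)2^j\theta$ whenever $x\in B_{2^jL}$ and $x_nu_k(x)\le0$. Taking the least admissible $j\ge0$, we get
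\[
|x_n|\le C\theta\Big(1+\frac{|x|}L\Big)^{3/2}\le C\theta\Big(1+\frac{|x'|}L\Big)^{3/2}+C\beta\Big(\frac{|x_n|}L\Big)^{1/2}|x_n|.
\]
If $|x|\le\beta^{-3/2}L$, the last term is at most $C\beta^{1/4}|x_n|$ and can be absorbed. This proves~\eqref{growth}.

Consider the closed sets
\[
\Gamma_k:=\Big\{\Big(\frac{x'}L,\frac{x_n}\theta\Big):\ u_k(x)=0\Big\}.
\]
Along a subsequence they converge in the sense of Kuratowski to a closed set $\Gamma$. That is, each point of $\Gamma$ is a limit of points of $\Gamma_k$, and each cluster point of such a sequence belongs to $\Gamma$. The set $\Gamma$ contains the origin. By~\eqref{growth} and the intermediate value theorem, it meets every vertical line, and
\begin{equation}\label{Gamma}
|\tau|\le C_0(1+|\eta|)^{3/2}\quad\mbox{for all }(\eta,\tau)\in\Gamma.
\end{equation}
Hence the functions
\[
\gamma_-(\eta):=\min\{\tau:(\eta,\tau)\in\Gamma\}\qquad\mbox{and}\qquad\gamma_+(\eta):=\max\{\tau:(\eta,\tau)\in\Gamma\}
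\]
are locally bounded in $\R^{n-1}$, and respectively lower and upper semicontinuous.

For $a\ge1$ we introduce the continuous function
\begin{equation}\label{infconv}
\gamma_a(\xi):=\min_{(\eta,\tau)\in\Gamma}\Big(\tau+\frac a2|\eta-\xi|^2\Big).
\end{equation}
By~\eqref{Gamma} the minimum exists. If $|\xi|\le M$, every minimum point satisfies
\begin{equation}\label{minpt}
\tau=\gamma_-(\eta)\qquad\mbox{and}\qquad|\eta-\xi|\le\frac{C_M}{\sqrt a}.
\end{equation}
In particular $\gamma_a$ increases pointwise to $\gamma_-$ as $a\to+\infty$.

\subsection{The surface of the centers}

Fix $a\ge1$, $M\ge1$ and $\eps\in(0,1/10)$. We use the barriers of Theorem~\ref{th:bar} with radius
\[
R:=\frac{L^2}{a\theta}=\frac L{a\beta},
\]
and we set $U:=B'_{ML}$. Below, $k$ is large depending on $a$, $M$ and $\eps$, and constants may depend on these parameters. Observe that $L=o(R)$ and $R=o(\beta^{-3/2}L)$, and that the bound for $|x_n|$ in~\eqref{growth} is $o(R)$ in $B_{15R}$.

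Consequently $u_k<0$ in $B_{15R}\cap\{x_n<-4R\}$. Lemma~\ref{lem:inf}, which is invariant under rotations, gives $u_k<w_{R,(y',-9R)}$ for all $y'\in U$. Let $\psi(y')$ be the first value $t>-9R$ for which $w_{R,(y',t)}$ touches $u_k$. We note that
\begin{equation}\label{cap}
\begin{gathered}
\mbox{if $x\in B_{R/2}$ and $u_k(x)=g_R(r-R)\in[s_*,0]$, then}\\
\psi(y')\le x_n-\sqrt{r^2-|x'-y'|^2}\quad\mbox{for all }y'\in U.
\end{gathered}
\end{equation}
Indeed, when $t$ equals the right-hand side, the barrier agrees with $u_k$ at $x$. The choice $x=0$, $r=R$ shows that $\psi$ is well defined and negative.

For each $y'\in U$, we put $y:=(y',\psi(y'))$, choose a point $x=x(y')$ at which $w_{R,y}$ touches $u_k$, and define
\[
r:=|x-y|\in[R-T,R],\qquad\nu:=\frac{x-y}r,\qquad z:=y+R\nu.
\]

\begin{lem}\label{lem:conv}
The functions $\Psi_k(\xi):=(\psi(L\xi)+R)/\theta$ converge to $\gamma_a$ uniformly in $B_M'$.

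Moreover, let $\xi_k\in B'_M$ converge to $\xi$ along a subsequence, and let $z_k:=z(L\xi_k)$. Then the points $(\eta_k,\tau_k):=(z_k'/L,z_{k,n}/\theta)$ are bounded, and each of their cluster points attains the minimum in~\eqref{infconv}.

In particular, $|x|\le CL$ and $\nu\to e_n$, uniformly for $y'\in U$.
\end{lem}

\begin{proof}
Write $\Psi_k$ for $\Psi_k(\xi_k)$. Any $(\eta,\tau)\in\Gamma$ is a limit of rescaled zeros of $u_k$. We apply~\eqref{cap} to these zeros, with $r=R$. Since $L^2/(R\theta)=a$ and $L=o(R)$, we get $\limsup_k\Psi_k\le\tau+\frac a2|\eta-\xi|^2$. Thus
\begin{equation}\label{upper}
\limsup_k\Psi_k\le\gamma_a(\xi).
\end{equation}

We have $|z_k|\le11R$, and by Lemma~\ref{lem:contact} there is a zero of $u_k$ at distance $o(1)$ from $z_k$. As $\theta\ge\theta_0$, the cluster points of $(\eta_k,\tau_k)$ belong to $\Gamma$, and~\eqref{growth} gives $|\tau_k|\le C(1+|\eta_k|)^{3/2}$.

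The point $z_k$ lies on the sphere of radius $R$ with highest point $(L\xi_k,\theta\Psi_k)$. This means that
\begin{equation}\label{sphere}
\Psi_k-\tau_k=\frac a2|\eta_k-\xi_k|^2+\frac a2\beta^2(\Psi_k-\tau_k)^2.
\end{equation}
By~\eqref{upper}, we deduce that $|\eta_k-\xi_k|^2\le C(1+|\eta_k|)^{3/2}$. So $\eta_k$ and $\tau_k$ are bounded, and so is $\Psi_k$, because $\Psi_k\ge\tau_k$.

If $(\eta_k,\tau_k)\to(\eta,\tau)$, then~\eqref{sphere} gives $\Psi_k\to\tau+\frac a2|\eta-\xi|^2\ge\gamma_a(\xi)$, and equality holds by~\eqref{upper}. As $\xi_k$ is arbitrary, the convergence and the bounds are uniform. Finally, $|x-z|\le T$ and $R|\nu-e_n|=|z-y-Re_n|\le CL$.
\end{proof}

We now set $\rho:=R-T-1$ and define $X:U\to\R^{n-1}$ by
\[
X(y'):=y'+\rho\,\nu'(y').
\]
By Lemma~\ref{lem:conv},
\begin{equation}\label{Xz}
|X-z'|=(T+1)|\nu'|\to0\quad\mbox{uniformly in }U.
\end{equation}

\begin{lem}\label{lem:ABP}
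For large $k$ we have $\Delta\psi\le2\eps/R$ in $U$, in the sense of distributions. Moreover, there is a set $U_0$ of full measure in $U$ such that, for every ball $D\subset U$, the set $X(D\cap U_0)$ is measurable and
\begin{equation}\label{meas}
|X(D\cap U_0)|\ge(1-2\eps)|D|.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: semiconcavity.} We apply~\eqref{cap} with $x=x(y_0')$ and $r=r(y_0')$. Equality holds at $y'=y_0'$, since $\nu_n>0$. As a function of $y'\in U$, the right-hand side of~\eqref{cap} has gradient $o(1)$ and Hessian at most $\frac2R\,{\rm Id}$, because $|x'-y'|\le CL=o(R)$. So $\psi$ is the minimum of a family of such functions. Therefore $\psi-|y'|^2/R$ is concave, and $|\nabla\psi|=o(1)$ uniformly.

By Alexandrov's theorem (see~\cite[Chapter~14]{Vi}), there is a set $U_0$ of full measure at whose points $\psi$ has a second order Taylor expansion, and $\nabla\psi$, restricted to its domain, is differentiable with derivative $D^2\psi$. At such points, equality in~\eqref{cap} shows that $\nu$ is the upward unit normal to the graph of $\psi$.

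\smallskip
\emph{Step 2: the curvature inequality.} Fix $y'\in U_0$. Let $\kappa_1,\dots,\kappa_{n-1}$ be the principal curvatures of the graph at $y$ with respect to $\nu$, and let $\vv_1,\dots,\vv_{n-1}$ be orthonormal principal directions. The curve $y_i(s):=(y'+s\vv_i',\psi(y'+s\vv_i'))$ satisfies
\[
y_i(s)=y+s\vv_i+O(s^2)\qquad\mbox{and}\qquad(y_i(s)-y)\cdot\nu=\frac{\kappa_i}2s^2+o(s^2).
\]

By Theorem~\ref{th:bar}, $s_*<u_k(x)<0$ and $\nabla u_k(x)\ne0$. So $\zeta:=g_R^{-1}(u_k)$ is of class $C^2$ near $x$. All the barriers centered on the graph lie above $u_k$. Hence
\begin{equation}\label{two}
\zeta(\tilde x)\le|\tilde x-\tilde y|-R
\end{equation}
for $\tilde x$ near $x$ and $\tilde y$ near $y$ on the graph, with equality at $(x,y)$. Taking $\tilde y=y$, we find $\nabla\zeta(x)=\nu$ and $\partial_{\nu\nu}\zeta(x)\le0$.

Next, for $\lambda\in\R$, we take $\tilde x=x+s\vv_i$ and $\tilde y=y_i(\lambda s)$. Then
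\[
|\tilde x-\tilde y|^2=r^2+\big((1-\lambda)^2-r\kappa_i\lambda^2\big)s^2+o(s^2).
\]
With $b_i:=1-r\kappa_i$, inequality~\eqref{two} gives
\[
r\,\partial_{\vv_i\vv_i}\zeta(x)\le1-2\lambda+b_i\lambda^2\quad\mbox{for all }\lambda\in\R.
\]
This forces $b_i>0$, and the choice $\lambda=1/b_i$ yields $r\,\partial_{\vv_i\vv_i}\zeta(x)\le1-1/b_i$.

On the other hand, since $|\nabla\zeta(x)|=1$, equation~\eqref{eq} at $x$ reads
\[
F'(g_R)=\big((g_R')^{p-1}\big)'+(g_R')^{p-1}\Big(\sum_{i=1}^{n-1}\partial_{\vv_i\vv_i}\zeta+(p-1)\partial_{\nu\nu}\zeta\Big).
\]
By~\eqref{ode} we get $\sum_i\partial_{\vv_i\vv_i}\zeta(x)\ge-\eps/R$. As $r\le R$, we conclude that
\begin{equation}\label{key}
\sum_{i=1}^{n-1}\frac1{1-r\kappa_i}\le n-1+\eps.
\end{equation}
Using $1-b\le b^{-1}-1$ for $b>0$, and the inequality between the arithmetic and geometric means, we obtain
\begin{equation}\label{cons}
\sum_{i=1}^{n-1}\kappa_i\le\frac\eps r\qquad\mbox{and}\qquad\prod_{i=1}^{n-1}b_i\ge\Big(1+\frac\eps{n-1}\Big)^{1-n}\ge1-\eps.
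\end{equation}

\smallskip
\emph{Step 3: the Laplacian.} By Step~1 and~\eqref{cons}, in $U_0$ we have
\[
\Delta\psi=\sqrt{1+|\nabla\psi|^2}\sum_{i=1}^{n-1}\kappa_i+\frac{D^2\psi\,\nabla\psi\cdot\nabla\psi}{1+|\nabla\psi|^2}\le\frac{\eps+o(1)}R.
\]
The singular part of the Hessian of a semiconcave function is nonpositive. The first claim follows.

\smallskip
\emph{Step 4: the measure estimate.} We check that $X$ is injective. Suppose that $X(y_1')=X(y_2')$, and label the corresponding objects by $1$ and $2$. Up to exchanging them, $y_2+\rho\nu_2=y_1+\rho\nu_1+de_n$ with $d\ge0$. By~\eqref{cap}, applied to $x_1$ and $y_2'$, the point $y_2-de_n$ has distance at least $r_1$ from $x_1$. But
\[
x_1-(y_2-de_n)=(r_1-\rho)\nu_1+\rho\nu_2,
\]
and $0<\rho<r_1$. Hence $\nu_1=\nu_2$, and so $y_1'=y_2'$.

The restriction of $X$ to $U_0$ is differentiable, with $DX\,\vv_i'=(1-\rho\kappa_i)\vv_i'$. Since $1-\rho\kappa_i\ge\frac\rho rb_i$, we deduce from~\eqref{cons} that, for large $k$,
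\[
\det DX\ge\Big(\frac\rho R\Big)^{n-1}(1-\eps)\ge1-2\eps\quad\mbox{in }U_0.
\]
The set $U_0$ is a countable union of measurable sets on which $X$ is Lipschitz, so the area formula applies (see~\cite[3.1.8 and 3.2.5]{Fe}). It gives~\eqref{meas}.
\end{proof}

The whole construction can be repeated for the \emph{reflected} functions $-u_k(x',-x_n)$, whose potential is $F(-s)$ and whose profile is $-g(-t)$. In this way $\gamma_-$ is replaced by $-\gamma_+$.

\begin{cor}\label{cor:super}
The functions $\gamma_-$ and $-\gamma_+$ are superharmonic in $\R^{n-1}$.
\end{cor}

\begin{proof}
Lemma~\ref{lem:ABP} gives $\Delta\Psi_k\le2a\eps$ in $B'_M$, and so $\Delta\gamma_a\le2a\eps$ there, by Lemma~\ref{lem:conv}. Since $\gamma_a$ depends neither on $\eps$ nor on $M$, it is superharmonic in $\R^{n-1}$. The mean value inequality passes to $\gamma_-$ by monotone convergence. The claim for $\gamma_+$ follows by reflection.
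\end{proof}

\subsection{Exclusion of a second sheet and conclusion}

Assumption~\eqref{mult} is used only in the next lemma.

\begin{lem}\label{lem:one}
We have $\gamma_-=\gamma_+$ in $\R^{n-1}$.
\end{lem}

\begin{proof}
The function $\gamma_+-\gamma_-$ is nonnegative and subharmonic. Suppose that it does not vanish identically. Then, for some $c>0$, the closed set $Z:=\{\gamma_+-\gamma_-\ge c\}$ has positive measure.

Fix $\eps\in(0,1/10)$. Choose a ball $D\subset\R^{n-1}$, of radius $\ell$, with $|D\setminus Z|\le\eps|D|$, and let $D_1$ be the concentric ball with $|D_1|=(1-\eps)|D|$. Take $M$ with $D\subset B_M'$. By~\eqref{minpt}, we can take $a$ so large that the minimum points in~\eqref{infconv} satisfy $\eta\in D$ for all $\xi\in\overline{D_1}$.

By Lemma~\ref{lem:conv} and~\eqref{Xz}, for large $k$ the set $P_k^-:=L^{-1}X(LD_1\cap U_0)$ is contained in $D$. By~\eqref{meas}, $|P_k^-|\ge(1-3\eps)|D|$. Increasing $a$ if necessary, the reflected construction gives a set $P_k^+$ with the same properties. Hence
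\[
G_k:=P_k^-\cap P_k^+\cap Z\qquad\mbox{satisfies}\qquad|G_k|\ge(1-7\eps)|D|.
\]
We claim that
\begin{equation}\label{column}
\liminf_{k\to+\infty}\ \inf_{\eta\in G_k}\int_{-\eps\ell L}^{\eps\ell L}\e(u_k)(L\eta,x_n)\,dx_n\ge2\sigma.
\end{equation}

To see this, let $\eta_k\in G_k$, and assume up to subsequences that $\eta_k\to\eta\in Z$. Set $\phi_k:=u_k(L\eta_k,\cdot)$. The two constructions provide points $z_k^\pm$ whose horizontal components are at distance $o(1)$ from $L\eta_k$. Call $t_k^\pm$ their heights, in the original coordinates. By Lemmas~\ref{lem:conv} and~\ref{lem:contact},
\[
\frac{t_k^\pm}\theta\to\gamma_\pm(\eta)\qquad\mbox{and}\qquad\phi_k(t_k^\pm+\cdot)\to g\ \mbox{ in }C^1_{\rm loc}(I).
\]
In particular $t_k^+-t_k^-\ge c\theta_0/2$ for large $k$, and $\phi_k(t_k^\pm)\to0$.

Let $J\subset I$ be a compact interval containing $0$. For large $k$ we have $\phi_k'\ge c_J>0$ on both intervals $t_k^\pm+J$. If they met, we would get $\phi_k(t_k^+)-\phi_k(t_k^-)\ge c_Jc\theta_0/2$, which is false for large $k$. So they are disjoint. They lie in $(-\eps\ell L,\eps\ell L)$, because $\theta=o(L)$. Since $\e(u_k)\ge\mu(u_k)\partial_nu_k$, each of them contributes at least $\int_{g(J)}\mu-o(1)$ to the integral in~\eqref{column}. Letting $J$ increase to $I$, we obtain~\eqref{column}.

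The cylinder $LD\times(-\eps\ell L,\eps\ell L)$ is contained in a ball of radius $(1+\eps)\ell L$. We integrate~\eqref{column} over $G_k$ and use~\eqref{mult}, finding that
\[
2(1-7\eps)\le\Theta(1+\eps)^{n-1}.
\]
As $\Theta<2$, this is impossible for small $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
By Corollary~\ref{cor:super} and Lemma~\ref{lem:one}, $\Gamma$ is the graph of an entire harmonic function. This function vanishes at the origin and has subquadratic growth by~\eqref{Gamma}. So it equals $b\cdot\eta$ for some $b\in\R^{n-1}$.

Let $Q:=\{|x'|\le L,\ |x_n|\le L\}$. By~\eqref{growth}, the zeros of $u_k$ in $Q$ correspond to a uniformly bounded part of $\Gamma_k$. Hence, for large $k$, they all satisfy $|x_n-\beta b\cdot x'|\le\theta/2$. The sets
\[
Q^\pm:=Q\cap\Big\{\pm(x_n-\beta b\cdot x')>\frac\theta2\Big\}
\]
are convex and contain no zeros of $u_k$. They contain the points $\pm Le_n$, at which $\pm u_k>0$ by~\eqref{growth}. Thus $\pm u_k>0$ in $Q^\pm$. This gives $\theta(L_k)\le\theta_k/2$, a contradiction.
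\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:flat}]
By Proposition~\ref{prop:theta}, after a rotation, $\pm u>0$ in $\{\pm x_n>0\}$. Fix $d>0$ and any $\eps\in(0,1)$. For large $R$, Lemma~\ref{lem:inf} gives $u<w_{R,te_n}$ when $t=-9R$.

We increase $t$ up to $-R-d$. The spheres $\partial B_R(te_n)$ stay at distance at least $d$ from $\{u=0\}$, so no contact occurs if $R$ is large, by Lemma~\ref{lem:contact}. Thus $u<w_{R,-(R+d)e_n}$. Letting $R\to+\infty$ and then $d\to0$, we get $u(x)\le g(x_n)$. The opposite inequality follows by reflection.
\end{proof}

\section{Proofs of Theorems~\ref{th:mon} and~\ref{th:min}}\label{sec:main}

We may assume that $u$ is not constant. We restrict $F$ to $[\inf u,\sup u]$, make an affine change of the unknown, and add a constant to the new potential. This preserves the hypotheses and reduces us to the case
\begin{equation}\label{norm}
\inf_{\R^n}u=-1,\qquad\sup_{\R^n}u=1,\qquad\min_{[-1,1]}F=0.
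\end{equation}
In particular, $u$ takes every value in $(-1,1)$, and Lemma~\ref{lem:mod} applies.

\begin{prop}\label{prop:blow}
Let $u$ be a minimizer satisfying~\eqref{norm}, and assume that $F>0$ in $(-1,1)$.

Then $F(\pm1)=0$. Every sequence $L_k\to+\infty$ has a subsequence along which $u(L_k\,\cdot)\to\chi_E-\chi_{E^c}$ in $L^1_{\rm loc}$, with $E$ as in Theorem~\ref{th:cones}. If all the sets $E$ so obtained are half-spaces, then $u$ is one-dimensional.
\end{prop}

\begin{proof}
\emph{Step 1: monotonicity.} Inner variations do not change the range of $u$, so the energy is stationary with respect to them. Radial variations give
\[
\int_{B_r(x)}\big(n\,\e(u)-|\nabla u|^p\big)=r\int_{\partial B_r(x)}\big(\e(u)-|\nabla u|^{p-2}(\partial_ru)^2\big).
\]
Since $|\nabla u|^p\le\e(u)$ by Lemma~\ref{lem:mod}, the quantity $r^{1-n}\E(u,B_r(x))$ is nondecreasing in $r$. It is bounded, as one sees by replacing $u$ with a zero of $F$ in $B_{r-1}(x)$ and interpolating in the remaining shell. Hence
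\begin{equation}\label{mono}
r^{1-n}\E(u,B_r(x))\nearrow\Lambda\in(0,+\infty)\quad\mbox{as }r\to+\infty,
\end{equation}
and $\Lambda$ does not depend on $x$. With $u_k:=u(L_k\,\cdot)$, we have $\E_{L_k}(u_k,B_r)\to\Lambda r^{n-1}$.

\smallskip
\emph{Step 2: comparison.} Let $r<r'$. We claim that, if $|v_k|\le1$, $\sup_k\E_{L_k}(v_k,B_{r'})<+\infty$ and $v_k-u_k\to0$ in $L^1(B_{r'}\setminus B_r)$, then
\begin{equation}\label{glue}
\Lambda r^{n-1}\le\liminf_k\E_{L_k}(v_k,B_{r'}).
\end{equation}
The annulus $B_{r'}\setminus B_r$ contains $\lfloor(r'-r)L_k\rfloor$ disjoint concentric shells of width $1/L_k$. In one such shell $S$, interpolate between $v_k$ inside and $u_k$ outside by a linear radial cutoff. As $F$ is Lipschitz, the energy of the interpolation in $S$ is at most
\[
C\Big(\E_{L_k}(u_k,S)+\E_{L_k}(v_k,S)+L_k\int_S|u_k-v_k|\Big).
\]
The sum of these quantities over all the shells is $o(L_k)$, so one of them is $o(1)$. Minimality in the ball bounded by the outer sphere of that shell gives $\E_{L_k}(u_k,B_r)\le\E_{L_k}(v_k,B_{r'})+o(1)$, which is~\eqref{glue}.

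\smallskip
\emph{Step 3: the limit sets.} We have $F(u_k)\to0$ in $L^1_{\rm loc}$. If $F$ had only one zero, then $u_k$ would converge to it, and~\eqref{glue} with $v_k$ equal to this constant would give $\Lambda=0$. So $F$ satisfies~\eqref{dw}.

Theorem~\ref{th:gamma} now provides a subsequential limit $\chi_E-\chi_{E^c}$. Let $E'$ have locally finite perimeter and agree with $E$ outside $B_r$. Using in~\eqref{glue} a recovery sequence for $E'$, we get
\[
\sigma\Per(E,B_r)\le\Lambda r^{n-1}\le\sigma\Per(E',B_{r'})\quad\mbox{for }r<r'.
\]
The choice $E'=E$ shows that $\sigma\Per(E,B_r)=\Lambda r^{n-1}$ for all $r$. For a general $E'$, letting $r\nearrow r'$ shows that $E$ minimizes the perimeter.

\smallskip
\emph{Step 4: flatness.} Assume that all the limit sets are half-spaces. Then $\Lambda=\sigma\omega_{n-1}$, and~\eqref{mono} gives~\eqref{mult} with $\Theta=1$.

Consider a subsequence with limit set $E$, and a compact set $K\subset B_r\setminus\partial E$. Theorem~\ref{th:gamma}, used with $\Omega=B_r\setminus K$, shows that $\E_{L_k}(u_k,K)\to0$.

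Suppose that $|u_k(x_k)|\le1-\delta$ along a subsequence, with $\delta>0$ and $x_k\to x\notin\partial E$. Since $u$ is Lipschitz, $\E(u,B_1(L_kx_k))\ge c_\delta>0$. By~\eqref{mono}, $\E_{L_k}(u_k,B_\ell(x_k))\ge c_\delta\ell^{n-1}$ for each $\ell>0$ and large $k$. For small $\ell$ this is a contradiction.

Thus $|u_k|\to1$ locally uniformly away from $\partial E$. By continuity and $L^1$ convergence, $u_k\to\chi_E-\chi_{E^c}$ locally uniformly there. As the sequence $L_k$ was arbitrary, $u$ is asymptotically flat, and Theorem~\ref{th:flat} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:min}]
We check that $F>0$ in $(-1,1)$. For $p>2$ this is~\eqref{nointer}. For $p\le2$ we argue as in~\cite{CGS,FV1}. If $F(s_0)=0$ with $|s_0|<1$, then $F'(s_0)=0$, and~\eqref{F} gives $F(s)\le C|s-s_0|^2\le C'|s-s_0|^p$ in $[-1,1]$. By Lemma~\ref{lem:mod}, $|\nabla u|\le C|u-s_0|$. Since $u$ takes the value $s_0$, Gronwall's inequality gives $u\equiv s_0$, against~\eqref{norm}.

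The conclusion follows from Proposition~\ref{prop:blow} and Theorem~\ref{th:cones}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mon}]
Since $\nabla u$ never vanishes, Lemma~\ref{lem:mod} gives $F>0$ in $(-1,1)$. We first show that $u$ is a minimizer, following~\cite{AC,AAC,JM}.

The translates $u^t:=u(\cdot+te_n)$ converge in $C^1_{\rm loc}$ to $\underline u$ and $\overline u$, which are therefore solutions. Write $\underline u=\phi(x\cdot\nu)$ with $\phi$ nondecreasing, so that $\phi(-\infty)=-1$. The function $(\phi')^{p-1}$ has derivative $F'(\phi)$. Hence $F(\phi)-(\phi')^p/q$ is constant, and the constant is $F(-1)$. Thus
\begin{equation}\label{profile}
\e(\underline u)=(\phi')^p+F(-1).
\end{equation}
As $\phi'$ is bounded and integrable, $\E(\underline u,B_r)=F(-1)|B_r|+O(r^{n-1})$. In the same way, $\E(\overline u,B_r)=F(1)|B_r|+O(r^{n-1})$. On the other hand, $u\in C^2(\R^n)$ and
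\[
\Big|\frac d{dt}\E(u^t,B_r)\Big|=\Big|\int_{\partial B_r}|\nabla u^t|^{p-2}\,\partial_ru^t\,\partial_tu^t\Big|\le C\int_{\partial B_r}\partial_tu^t.
\]
Integrating in $t$, we get $|\E(\overline u,B_r)-\E(\underline u,B_r)|\le Cr^{n-1}$. So $F(-1)=F(1)$, and both vanish by~\eqref{norm}.

Let $\Phi$ be a primitive of $\mu$. Now $(\phi')^{p-1}=\mu(\phi)$, and~\eqref{profile} reads $\e(\underline u)=\partial_\nu\Phi(\underline u)$. For any $v$ with $|v|\le1$ we have $\e(v)\ge\partial_\nu\Phi(v)$, and the integral of the right-hand side depends only on the boundary values of $v$. So $\underline u$ minimizes the energy among competitors with values in $[-1,1]$. The same holds for $\overline u$.

Let $v\in u+W^{1,p}_0(B)$ with $|v|\le1$. Then $\min\{v,\underline u\}$ is a competitor for $\underline u$, and
\[
\E(\max\{v,\underline u\},B)+\E(\min\{v,\underline u\},B)=\E(v,B)+\E(\underline u,B).
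\]
Hence replacing $v$ by $\max\{v,\underline u\}$ does not increase the energy. Neither does taking next the minimum with $\overline u$. By Lemma~\ref{lem:AAC}, $u$ is a minimizer.

By Proposition~\ref{prop:blow}, it remains to show that each limit cone $E$ is a half-space. For $n\le7$ this is Theorem~\ref{th:cones}. For $n=8$ we recall the classical argument. The link $\Sigma:=\partial E\cap\partial B_1$ is a smooth closed minimal hypersurface of the sphere. Since $\chi_E$ is nondecreasing in $x_8$, the last component $N_8$ of the inner normal to $E$ is nonnegative. It is homogeneous of degree zero and solves the Jacobi equation, so
\[
\Delta_\Sigma N_8+|A|^2N_8=0\quad\mbox{on }\Sigma,
\]
where $A$ is the second fundamental form. Integrating over $\Sigma$ gives $|A|^2N_8\equiv0$. Then $N_8$ is constant on each component of $\Sigma$.

If $N_8\equiv0$, then $E$ is invariant in the direction $e_8$, and it is a half-space by Theorem~\ref{th:cones}. Otherwise $A\equiv0$ on some component, which is therefore an equator. Any other component would lie in an open hemisphere. This is impossible, since linear functions have zero average on closed minimal hypersurfaces of the sphere. So $E$ is a half-space in this case too.
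\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:mod} and~\ref{lem:AAC}}\label{app}

Both lemmas are usually stated for more regular potentials. We check that~\eqref{F} suffices.

\begin{proof}[Proof of Lemma~\ref{lem:mod}]
Let $P:=|\nabla u|^p/q-F(u)$, and suppose that $M:=\sup P>0$. Replacing $u$ by a limit of its translates, we may assume that the supremum is attained. Near a point where $P=M$ we have $\nabla u\ne0$, so $u$ is of class $C^2$. There we set
\[
\nu:=\frac{\nabla u}{|\nabla u|},\qquad V:=|\nabla u|^{p-2}\nabla u,\qquad A:=|\nabla u|^{p-2}\big({\rm Id}+(p-2)\nu\otimes\nu\big).
\]
Then $DV=AD^2u$, $\dive V=F'(u)$ and $A\nabla P=(p-1)(DV\,V-V\dive V)$. For any $C^1$ vector field one has, by mollification,
\[
\dive(DV\,V-V\dive V)=\tr\big((DV)^2\big)-(\dive V)^2
\]
in the sense of distributions. Moreover,
\[
\tr\big((DV)^2\big)=\big|A^{1/2}D^2u\,A^{1/2}\big|^2\ge\big((p-1)|\nabla u|^{p-2}\partial_{\nu\nu}u\big)^2=\Big(F'(u)+\frac{\partial_\nu P}{|\nabla u|}\Big)^2.
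\]
Therefore, in the weak sense,
\[
\dive(A\nabla P)\ge\frac{2(p-1)F'(u)}{|\nabla u|}\,\partial_\nu P.
\]
By the strong maximum principle~\cite[Theorem~8.19]{GT}, the closed set $\{P=M\}$ is open. Hence $|\nabla u|^p\ge qM$ in $\R^n$. Then $u$ is unbounded along its gradient lines, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:AAC}]
Let $u^t:=u(\cdot+te_n)$. For $t>0$, let $\pi_t(x,s)$ be the point of $[u^{-t}(x),u^t(x)]$ closest to $s$, and put
\[
G(x,s):=F(u(x))+\int_{u(x)}^sF'\big(\pi_t(x,\lambda)\big)\,d\lambda.
\]
Then $G(x,s)=F(s)$ for $s\in[u^{-t}(x),u^t(x)]$, and $\partial_sG$ is bounded and continuous. So the functional $\int_B\big(|\nabla w|^p/p+G(x,w)\big)$ has a minimizer $w$ in $u+W^{1,p}_0(B)$. It solves $\Delta_pw=F'(\pi_t(x,w))$ and belongs to $C(\overline B)\cap C^1(B)$.

In $\{w>u^t\}$ the equations for $w$ and $u^t$ have the same right-hand side. Testing their difference with $(w-u^t)^+$, we get $w\le u^t$. Similarly $w\ge u^{-t}$. Hence $w$ solves~\eqref{eq} in $B$.

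Let $\tau\in[0,t]$ be the least number such that $w\le u^\tau$ in $\overline B$. If $\tau>0$, the two functions agree at an interior point and differ on $\partial B$, against (T). So $w\le u$, and in the same way $w\ge u$. Thus $u$ minimizes $\E(\cdot,B)$ among competitors lying between $u^{-t}$ and $u^t$.

Finally, let $v$ be as in the statement. We have just shown that $\E(u,B)\le\E(\pi_t(\cdot,v),B)$. As $t\to+\infty$, we have $u^{-t}\to\underline u$ and $u^t\to\overline u$ in $C^1(\overline B)$, and therefore $\pi_t(\cdot,v)\to v$ in $W^{1,p}(B)$. The claim follows.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AAC} G. Alberti, L. Ambrosio and X. Cabr\'e, \emph{On a long-standing conjecture of E. De Giorgi: symmetry in 3D for general nonlinearities and a local minimality property}, Acta Appl. Math. 65 (2001), 9--33.

\bibitem{AC} L. Ambrosio and X. Cabr\'e, \emph{Entire solutions of semilinear elliptic equations in $\R^3$ and a conjecture of De Giorgi}, J. Amer. Math. Soc. 13 (2000), 725--739.

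\bibitem{B} G. Bouchitt\'e, \emph{Singular perturbations of variational problems arising from a two-phase transition model}, Appl. Math. Optim. 21 (1990), 289--314.

\bibitem{Ca} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997), 623--665.

\bibitem{CC} L. Caffarelli and A. C\'ordoba, \emph{Uniform convergence of a singular perturbation problem}, Comm. Pure Appl. Math. 48 (1995), 1--12.

\bibitem{CGS} L. Caffarelli, N. Garofalo and F. Segala, \emph{A gradient bound for entire solutions of quasi-linear equations and its consequences}, Comm. Pure Appl. Math. 47 (1994), 1457--1473.

\bibitem{CFFFS} H. Chan, X. Fern\'andez-Real, A. Figalli, E. Florit-Simon and J. Serra, \emph{Stable solutions of the Allen--Cahn equation in dimension three are one-dimensional}, arXiv:2609.30194.

\bibitem{DG} E. De Giorgi, \emph{Convergence problems for functionals and operators}, in: Recent Methods in Nonlinear Analysis (Rome, 1978), Pitagora, Bologna, 1979, 131--188.

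\bibitem{DKW} M. del Pino, M. Kowalczyk and J. Wei, \emph{On De Giorgi's conjecture in dimension $N\ge9$}, Ann. of Math. 174 (2011), 1485--1569.

\bibitem{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

\bibitem{DFGV} S. Dipierro, A. Farina, G. Giacomin and E. Valdinoci, \emph{Density estimates for a nonlocal variational model with a degenerate double-well potential via the Sobolev inequality}, arXiv:2502.13400.

\bibitem{DFV} S. Dipierro, A. Farina and E. Valdinoci, \emph{Density estimates for degenerate double-well potentials}, SIAM J. Math. Anal. 50 (2018), 6333--6347.

\bibitem{FV1} A. Farina and E. Valdinoci, \emph{A pointwise gradient estimate in possibly unbounded domains with nonnegative mean curvature}, Adv. Math. 225 (2010), 2808--2827.

\bibitem{FV2} A. Farina and E. Valdinoci, \emph{1D symmetry for solutions of semilinear and quasilinear elliptic equations}, Trans. Amer. Math. Soc. 363 (2011), 579--609.

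\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{GG} N. Ghoussoub and C. Gui, \emph{On a conjecture of De Giorgi and some related problems}, Math. Ann. 311 (1998), 481--491.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Gi} E. Giusti, \emph{Minimal Surfaces and Functions of Bounded Variation}, Birkh\"auser, 1984.

\bibitem{JM} D. Jerison and R. Monneau, \emph{Towards a counter-example to a conjecture of De Giorgi in high dimensions}, Ann. Mat. Pura Appl. 183 (2004), 439--467.

\bibitem{LLW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Stable De Giorgi conjecture of the Allen--Cahn equation in $\R^3$}, arXiv:2609.21680.

\bibitem{LWW} Y. Liu, K. Wang and J. Wei, \emph{Global minimizers of the Allen--Cahn equation in dimension $n\ge8$}, J. Math. Pures Appl. 108 (2017), 818--840.

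\bibitem{M1} L. Modica, \emph{A gradient bound and a Liouville theorem for nonlinear Poisson equations}, Comm. Pure Appl. Math. 38 (1985), 679--684.

\bibitem{M2} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987), 123--142.

\bibitem{M3} L. Modica, \emph{Monotonicity of the energy for entire solutions of semilinear elliptic equations}, in: Partial Differential Equations and the Calculus of Variations, Vol.~II, Birkh\"auser, 1989, 843--850.

\bibitem{OA} OpenAI, \emph{A positive resolution of De Giorgi's conjecture in dimension eight}, preprint (2026), github.com/openai/math.

\bibitem{S1} O. Savin, \emph{Regularity of flat level sets in phase transitions}, Ann. of Math. 169 (2009), 41--78.

\bibitem{S2} O. Savin, \emph{Some remarks on the classification of global solutions with asymptotically flat level sets}, Calc. Var. Partial Differential Equations 56 (2017); arXiv:1610.03448.

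\bibitem{SZ} O. Savin and C. Zhang, \emph{Density estimates for Ginzburg--Landau energies with degenerate double-well potentials}, arXiv:2506.17000.

\bibitem{Si} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. 88 (1968), 62--105.

\bibitem{To} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\bibitem{VSS} E. Valdinoci, B. Sciunzi and O. Savin, \emph{Flat level set regularity of $p$-Laplace phase transitions}, Mem. Amer. Math. Soc. 182 (2006), no.~858.

\bibitem{Va} J. L. V\'azquez, \emph{A strong maximum principle for some quasilinear elliptic equations}, Appl. Math. Optim. 12 (1984), 191--202.

\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem{Wa} K. Wang, \emph{A new proof of Savin's theorem on Allen--Cahn equations}, J. Eur. Math. Soc. 19 (2017), 2997--3051.

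\end{thebibliography}

\end{document}
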